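\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\capp}{\operatorname{Cap}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The $L^q$ dimensions of harmonic measure]{A Jones--Wolff theorem in higher dimensions for the $L^q$ dimensions of harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the harmonic measure of an arbitrary domain in $\R^{n+1}$, $n\ge2$, has lower $L^q$ dimension at most $n$ for every $q\ge 2-1/n$. The value $n$ is optimal, and no capacity density condition is required. We also show that this bound fails for every $1<q\le 9/8$ and every $n\ge2$. The counterexample is built from the electrostatic potential of a plane with a circular hole.
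\end{abstract}
\maketitle

\section{Introduction}

By the theorem of Jones and Wolff \cite{JW}, planar harmonic measure has Hausdorff dimension at most $1$. Wolff \cite{W} discovered that the corresponding bound $n$ is false in $\R^{n+1}$ for $n\geq2$ (see also \cite{LVV}), and Bourgain \cite{Bo} proved that the dimension stays away from $n+1$. Bishop and Jones expected the sharp bound to be $n+1-1/n$. This has just been disproved by Colbrook and Sadeghi \cite{CS} and by Badger and Jain \cite{BJ}: the dimension is less than $n+e^{-2}$, and less than $102/49$ in $\R^3$. The sharp value is unknown.

A result of Tolsa \cite{T} indicates that the number $n$ keeps a special role. Under a local capacity density condition, harmonic measure and $\HH^s$ cannot be equivalent on a set of positive finite measure when $s>n$. So a harmonic measure of dimension larger than $n$ has to be unevenly distributed. The purpose of this paper is to measure how uneven it must be, and in this way to recover the Jones--Wolff bound in all dimensions.

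For a finite measure $\mu$ in $\R^{n+1}$, write
$$\Theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad M_s\mu(x)=\sup_{r>0}\frac{\mu(B(x,r))}{r^s}.$$
For $q>1$, the lower $L^q$ dimension (or R\'enyi dimension) of $\mu$ is
$$\dim_q\mu=\liminf_{r\to0}\frac{\log\int\mu(B(x,r))^{q-1}\,d\mu(x)}{(q-1)\log r}.$$
It is non-increasing in $q$ and does not exceed the Hausdorff dimension of any set of positive measure. For $q=2$ it is the correlation dimension.

\begin{theorem}\label{teo1}
Let $n\ge2$, let $\omega$ be the harmonic measure of a domain $\Omega\subset\R^{n+1}$, and let $B$ be an open ball with $\omega(B)>0$. Then
\begin{align}
\int_0^1\!\!\int_B\Theta_\omega(x,r)^{q-1}\,d\omega(x)\,\frac{dr}r&=\infty&&\text{for } q\ge 2-\tfrac1n,\label{eq1}\\
\limsup_{r\to0}\int_B\Theta_\omega(x,r)^{q-1}\,d\omega(x)&>0&&\text{for } q> 2-\tfrac1n.\label{eq2}
\end{align}
In particular, $\dim_q\omega\le n$ for all $q\ge2-1/n$.
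\end{theorem}

A ball gives equality, so the theorem determines the largest possible $L^q$ dimension for these $q$. It also has a consequence for the one-phase problem. By \cite{AHM}, if $\HH^n(E)<\infty$ and $\omega|_E\ll\HH^n$, then $\omega|_E$ is $n$-rectifiable. We can produce such a set from an upper bound on $\omega$ alone.

\begin{corollary}\label{coro}
In the situation of Theorem \ref{teo1}, suppose that $\int_B(M_n\omega)^\kappa\,d\omega<\infty$ for some $\kappa>1-1/n$. Then $B$ contains an $n$-rectifiable set of positive harmonic measure on which $\omega\ll\HH^n$.
\end{corollary}

Our second theorem shows that Wolff's phenomenon reaches a definite distance into the $L^q$ spectrum.

\begin{theorem}\label{teo2}
There is a self-similar Cantor set $E\subset\R^3$ such that, for every $n\ge2$, the harmonic measure of $(\R^3\setminus E)\times\R^{n-2}$ satisfies $\dim_{9/8}\omega>n$.
\end{theorem}

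In this example $(M_n\omega)^{1/8}$ is integrable and all rectifiable sets have zero harmonic measure, so Corollary \ref{coro} is false for $\kappa=1/8$. Let $q_n$ be the infimum of the exponents $q>1$ for which $\dim_q\omega\le n$ in all domains of $\R^{n+1}$. The two theorems say that
$$\frac98\le q_n\le 2-\frac1n.$$
In $\R^3$, the transition thus takes place between $9/8$ and $3/2$. We do not determine $q_n$, and we do not improve the bounds on Hausdorff dimension in \cite{CS,BJ}. Those bounds apply also to $\dim_q$, but by Wolff's example no estimate for the Hausdorff dimension can yield the value $n$.

The exponent $2-1/n$ comes from the theorem of Stein and Weiss \cite{SW} that $|\nabla u|^\kappa$ is subharmonic when $u$ is harmonic in an open subset of $\R^{n+1}$ and $\kappa\ge1-1/n$. For smooth sets, the same fact underlies the inequalities of Agostiniani and Mazzieri \cite{AM} for the gradient of the capacitary potential. Testing a Bochner formula against functions of the Green function is the method of \cite{LV} and \cite{T}. To apply it in arbitrary domains, we replace the usual comparison between the Green function and harmonic measure, which needs capacity density, by a fractional version of Glaeser's inequality \cite{G}.

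The plan for Theorem \ref{teo2}, namely to find one favorable modification of a half-space and repeat it at smaller scales, is Wolff's. His modification is a small perturbation. Ours is the classical aperture problem of electrostatics \cite[\S3.13]{J}, for which the gain can be computed. The last step uses a comparison of cylinder masses which goes back to Carleson \cite{C}. Approximation by self-similar sets appears also in \cite{CS}.

\section{Preliminaries}

The notation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. We write $m_Bf$ for the mean of $f$ over a ball $B$.

\subsection{Capacity and harmonic measure}
Let $\EE(x)=c_n|x|^{1-n}$, with $-\Delta\EE=\delta_0$, and let $U\mu=\EE*\mu$. For a compact set $F$, let $e_F$ be its capacitary measure, of mass $\capp F$, and put $u_F=1-Ue_F$. Then $0\le u_F\le1$, $\Delta u_F=e_F$, and $u_F=0$ quasi-everywhere (q.e.) on $F$.

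If $\omega$ has pole $p$, the function $g=\EE(\cdot-p)-U\omega$ is non-negative, agrees with the Green function in $\Omega$, and vanishes q.e.\ outside $\Omega$. Hence it vanishes $\omega$-a.e. Away from $p$ it is subharmonic, locally bounded and in $W^{1,2}_{loc}$, with $\Delta g=\omega$. In particular, $\nabla g=0$ a.e.\ on $\{g=0\}$.

A non-negative subharmonic function $u$ satisfies
\begin{equation}\label{eqmean}
\begin{gathered}
\Delta u(B(x,r))\lesssim r^{n-1}m_{B(x,2r)}u,\\
m_{B(x,r)}u\lesssim\int_0^r\frac{\Delta u(B(x,s))}{s^n}\,ds\quad\text{if }u(x)=0.
\end{gathered}
\end{equation}

\subsection{A gradient estimate for non-negative potentials}

\begin{lemma}\label{lemgl}
Let $5/4\le\gamma\le5/3$ and $0<r_0\le1$, and let $\mu$ be a finite measure. Suppose that $v=H\pm U\mu$ is non-negative in $B(x,r_0)$, with $H\in C^2$. Let $A\ge \sup_{B(x,r_0)}|\nabla^2H|+r_0^{-2}v(x)$ and $M=A+M_{n-1+\gamma}\mu(x)$. If $M<\infty$, then
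$$|\nabla v(x)|\le C(n)\,v(x)^{1-1/\gamma}M^{1/\gamma}.$$
\end{lemma}

Here $\nabla U\mu(x)=\nabla\EE*\mu(x)$ converges absolutely. It agrees a.e.\ with the weak gradient.

\begin{proof}
Let $r\le r_0$ and $s=|x-z|$. The mean over $y\in B(x,r)$ of
$$|\EE(y-z)-\EE(x-z)-\nabla\EE(x-z)\cdot(y-x)|$$
is at most $C\min(rs^{-n},r^2s^{-n-1})$. We integrate with respect to $\mu$ over dyadic annuli. Since $1<\gamma<2$, the mean of $|v(y)-v(x)-\nabla v(x)\cdot(y-x)|$ is at most $CMr^\gamma$. As $v\ge0$, averaging over the half of the ball where $\nabla v(x)\cdot(y-x)\le0$ gives
$$r|\nabla v(x)|\lesssim v(x)+Mr^\gamma.$$
Take $r=(v(x)/M)^{1/\gamma}\le r_0$, or let $r\to0$ if $v(x)=0$.
\end{proof}

\section{The key inequality and the proof of Theorem \ref{teo1}}

By shrinking $B$ we may assume that $p\notin\overline B$. Fix $\zeta\in C_c^\infty(B)$ with $0\le\zeta\le1$ and $\int\zeta^2d\omega>0$. Put $Z=\supp\zeta$ and $\mu=\omega|_B$. For $2-1/n\le q\le2$ and $0\le\theta\le1/2$, set
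$$S(r)=\int_B\Theta_\omega(x,r)^{q-1}d\omega(x),\qquad \Sigma_\theta=1+\sum_{k\ge0}2^{-k\theta}S(2^{-k}),\qquad\kappa=q-1-\theta.$$
In this section the constants may depend on $\Omega,p,B,\zeta$, but not on $\theta$ or on the parameters $\alpha,\tau$ below.

\subsection{The key inequality}

\begin{lemma}\label{lemM}
Let $\gamma=(2+\kappa)/q$ and $M=1+M_{n-1+\gamma}\mu$. Then $\int_ZM^q\,dx\lesssim\Sigma_\theta$. If $v=g$, or if $v=U(\mu|_W)$ for a Borel set $W$, then
\begin{equation}\label{eqgl}
|\nabla v|^{2+\kappa}\lesssim v^{1-\theta}M^q\quad\text{a.e. in }Z.
\end{equation}
\end{lemma}

\begin{proof}
We have $5/4\le\gamma\le5/3$. The function $g+U\mu$ is harmonic in $B$, and all the functions $v$ lie between $0$ and $\EE(\cdot-p)$. So \eqref{eqgl} is Lemma \ref{lemgl} raised to the power $2+\kappa$. By Fubini's theorem,
$$\int\Big(\frac{\mu(B(x,r))}{r^{n-1+\gamma}}\Big)^qdx\lesssim r^{n+1-(n-1+\gamma)q}\int\mu(B(y,2r))^{q-1}d\mu(y)\lesssim r^\theta S(2r).$$
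We sum over dyadic $r\le1/2$. The larger radii contribute a bounded amount to $M$.
\end{proof}

\begin{lemma}[Key inequality]\label{lemkey}
Suppose that $\kappa\ge1-1/n$ and $\Sigma_\theta<\infty$. For all $\tau>0$ and all $\alpha\in(0,1/2]$ with $\alpha\ge\theta$,
$$\frac1{\tau^2}\int_{\{g<\tau\}}|\nabla g|^{2+\kappa}\Big(\frac g\tau\Big)^\alpha\zeta^2\,dx\lesssim 1+\frac{\alpha\,\Sigma_\theta}{\tau^{1+\alpha}}.$$
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eqtest}
\int|\nabla g|^\kappa\Big[\psi''(g)|\nabla g|^2\zeta^2+2\psi'(g)\nabla g\cdot\nabla\zeta^2+\psi(g)\Delta\zeta^2\Big]dx\ge0
\end{equation}
whenever $\psi\ge0$ is smooth and vanishes on $(-\infty,t]$ for some $t>0$. Since $\psi'(g)=0$ $\omega$-a.e., the bracket is the distributional Laplacian of $\psi(g)\zeta^2$. This function is supported in the compact set $F=Z\cap\{g\ge t\}$, and $\omega(F)=0$.

The set $F$ may contain irregular boundary points, so we approximate. Let $W_j\subset B$ be open sets decreasing to $F$, and put $v_j=U(\mu|_{W_j})$. Then $g+v_j$ is harmonic in $W_j$, and $|\nabla(g+v_j)|^\kappa$ is subharmonic there by the Stein--Weiss theorem. Hence \eqref{eqtest} holds with this function in place of the first factor. The functions $v_j$ tend to $0$ boundedly on $Z$. By Lemma \ref{lemM} and dominated convergence, $\nabla v_j\to0$ in $L^{2+\kappa}(Z)$. Also $\nabla g\in L^{2+\kappa}(Z)$, and \eqref{eqtest} follows from H\"older's inequality.

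Since $g$ is bounded on $Z$ and $\alpha\ge\theta$, Lemma \ref{lemM} gives
\begin{equation}\label{eqI}
I:=\int_{\{g>0\}}|\nabla g|^{2+\kappa}g^{\alpha-1}\zeta^2\,dx\lesssim\Sigma_\theta.
\end{equation}
Let $\Psi(s)=(s/(1+s))^{1+\alpha}$, so that
$$\Psi'(s)=\frac{(1+\alpha)s^\alpha}{(1+s)^{2+\alpha}},\qquad\Psi''(s)=(1+\alpha)\frac{\alpha s^{\alpha-1}-2s^\alpha}{(1+s)^{3+\alpha}}.$$
Apply \eqref{eqtest} to $\Psi(s/\tau)\chi(s/t)$, where $\chi\ge0$ is smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The second derivatives of these functions are $O_\tau(s^{\alpha-1})$, uniformly in $t$. By \eqref{eqI} we may let $t\to0$, and so \eqref{eqtest} holds for $\psi=\Psi(\cdot/\tau)$.

Write $f=g/\tau$. We have
$$\frac{2\Psi'(f)\,|\nabla f\cdot\nabla\zeta^2|}{1+\alpha}\le\frac{f^\alpha|\nabla f|^2\zeta^2}{(1+f)^{3+\alpha}}+4|\nabla\zeta|^2.$$
Therefore
$$\int|\nabla g|^\kappa\frac{f^\alpha|\nabla f|^2\zeta^2}{(1+f)^{3+\alpha}}\,dx\le\frac{\alpha I}{\tau^{1+\alpha}}+\int|\nabla g|^\kappa\big(4|\nabla\zeta|^2+|\Delta\zeta^2|\big)dx.$$
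The last integral is bounded because $\kappa\le1$. It remains to restrict the left hand side to $\{f<1\}$.
\end{proof}

\subsection{Proof of Theorem \ref{teo1}}
By H\"older's inequality, \eqref{eq2} for $q=2$ implies \eqref{eq2} for $q>2$. Also $S(r')\gtrsim S(r)$ for $r\le r'\le2r$, so \eqref{eq2} implies \eqref{eq1}. Thus we have to exclude two possibilities:
\begin{itemize}
\item[(a)] $q=2-1/n$ and $\Sigma_0<\infty$;
\item[(b)] $2-1/n<q\le2$ and $S(r)\to0$ as $r\to0$.
\end{itemize}
In case (a), use Lemma \ref{lemkey} with $\theta=0$ and let $\alpha\to0$. In case (b), use it with $\alpha=\theta\to0$, noting that $\theta\Sigma_\theta\to0$. In both cases Fatou's lemma yields
\begin{equation}\label{eqtau}
\int_{\{g<\tau\}}|\nabla g|^{q+1}\zeta^2\,dx\lesssim\tau^2\quad\text{for all }\tau>0.
\end{equation}
Now test the equation $\Delta g=\omega$ with $(1-g/\tau)_+\zeta^2$. Since $g=0$ $\omega$-a.e.,
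$$\int\zeta^2d\omega=\frac1\tau\int_{\{g<\tau\}}|\nabla g|^2\zeta^2\,dx-\int\Big(1-\frac g\tau\Big)_+\nabla g\cdot\nabla\zeta^2\,dx.$$
As $\tau\to0$, the last integral tends to $0$ by dominated convergence. By \eqref{eqtau} and H\"older's inequality, the first term on the right is $O(\tau^{4/(q+1)-1})=O(\tau^{1/3})$. Hence $\int\zeta^2d\omega=0$, a contradiction. \qed

\begin{proof}[Proof of Corollary \ref{coro}]
Apply \eqref{eq2} with $q=1+\kappa$. By the reverse Fatou lemma, there is $c>0$ such that
$$G=\Big\{x\in B:\ c\le\limsup_{r\to0}\Theta_\omega(x,r)\le c^{-1}\Big\}$$
has positive harmonic measure. The density theorems give $\HH^n(G)<\infty$ and $\omega|_G\ll\HH^n$. The theorem from \cite{AHM} quoted in the introduction applies.
\end{proof}

\section{The aperture and the stacks of plates}

From now on $q=9/8$. We work in $\R^3$, with points $X=(x,t)\in\R^2\times\R$. The letter $\sigma$ denotes area on horizontal planes, and $D_0$ is the closed unit disc in $\{t=0\}$.

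The idea is the following. A hole in a conducting plane lets part of the flux through, and this part spreads thinly over the back face. The effect outweighs the concentration at the rim, and the integral of the $q$-th power of the density decreases. By repeatedly placing perforated screens in front of existing plates, we will make this integral as small as we wish.

\subsection{One hole}
Use the oblate spheroidal coordinates
$$|x|^2=(1+\xi^2)(1-\eta^2),\qquad|t|=\xi\eta,\qquad\xi\ge0,\quad 0\le\eta\le1.$$
The function
$$w=\frac\eta\pi\,(1-\xi\operatorname{arccot}\xi)$$
is non-negative, continuous, harmonic for $t\ne0$, and $O(|t|\,|X|^{-3})$ at infinity. On $\{t=0,\ |x|<1\}$ we have $\partial w/\partial|t|=\eta^{-1}\partial_\xi w=-1/2$. On $\{t=0,\ |x|>1\}$ we have $w=0$, and $\partial w/\partial|t|=\xi^{-1}\partial_\eta w$ equals
$$h(x)=\frac{\tan\phi-\phi}{\pi},\qquad\text{where }|x|=\frac1{\sin\phi},\quad0<\phi<\frac\pi2.$$
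Thus $t_++w$ is harmonic across the hole, and its normal derivatives on the two faces of the perforated plane are $1+h$ and $h$. Notice that $h\approx(|x|-1)^{-1/2}$ near the rim and $h\approx|x|^{-3}$ at infinity. We set $h=0$ for $|x|\le1$.

\begin{lemma}\label{lemJ}
We have $\displaystyle J:=\int_{|x|>1}\big[(1+h)^q+h^q-1\big]\,dx-\pi<0$.
\end{lemma}

\begin{proof}
Since $|x|^2-1=\cot^2\phi$ and $dh=\pi^{-1}\tan^2\phi\,d\phi$, integration by parts gives
$$J+\pi=q\int_0^{\pi/2}\big[(1+h)^{1/8}+h^{1/8}\big]\,d\phi.$$
With $\phi=\pi s/2$, we must therefore prove that
\begin{equation}\label{eq169}
\int_0^1h^{1/8}\,ds+\int_0^1(1+h)^{1/8}\,ds<\frac{16}9.
\end{equation}
Let $b_j=(j+\frac12)\pi$ for $j\geq0$. The partial fraction expansion of the tangent shows that
$$\tan\phi-\phi=\sum_{j\ge0}\frac{2\phi^3}{b_j^2(b_j^2-\phi^2)}\le\frac{\phi^3}{3(1-s^2)}.$$
As $\pi^2/24<5/12$, we get
$$h\le\frac{5s^3}{12(1-s^2)},\qquad1+h\le\frac{1-y}{1-s^2},\qquad\text{where }y=s^2-\frac5{12}s^3.$$

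Put $I_\beta=\int_0^1s^\beta(1-s^2)^{-1/8}ds$. Then $I_1=4/7$, $I_2=4I_0/11$, and $I_3=32/105$. Write $(1-s^2)^{-1/8}=\sum a_js^{2j}$, where $a_0=1$, $a_1=1/8$, $a_2=9/128$, and $0<a_j<1/20$ for $j\ge3$. For $0\le\beta\le1$,
$$I_\beta=\frac47+(1-\beta)\sum_{j\ge0}\frac{a_j}{(2j+1+\beta)(2j+2)}.$$
The terms with $j\ge3$ in this series add up to less than $\frac1{20}(\log2-\frac{37}{60})<0.00383$. It follows that $I_0<1.0881$ and $I_{3/8}<0.8083$.

Since $(5/12)^{1/8}<0.897$, the first integral in \eqref{eq169} is less than $0.726$. For the second we use $(1-y)^{1/8}\le1-y/8-7y^2/128$ and $\int_0^1y^2ds>0.0859$. It is at most
$$\frac{21}{22}\,I_0+\frac1{63}-\frac7{128}\cdot0.0859<1.05.$$
Finally, $0.726+1.05<16/9$.
\end{proof}

\subsection{A periodic screen}
For a large $\ell\ge10$, let $Q=[-\ell/2,\ell/2]^2$. Let $\Sigma$ be the plane $\{t=0\}$ with the open unit discs centered at $\ell\mathbb Z^2$ removed. The function $H=\sum_{j\in\mathbb Z^2}h(\cdot-\ell j)$ satisfies $0\le H-h\le C_0\ell^{-3}$ in $Q$. Put $\lambda=(1-2C_0\ell^{-3})^{-1}$ and
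$$W(x,t)=t_++\lambda\sum_{j\in\mathbb Z^2}w(x-\ell j,t).$$
Then $W$ is continuous and vanishes on $\Sigma$, and $0\le W-t_+\le C_\ell$ for some constant $C_\ell$. In the holes,
$$\Delta W=(1-\lambda+2\lambda H)\,\sigma\le0,$$
so $W$ is superharmonic outside $\Sigma$. Its normal derivatives on the two faces of $\Sigma$ are $1+\lambda H$ and $\lambda H$.

On $Q\setminus D_0$ we have $\lambda H\lesssim h$. By dominated convergence,
$$\int_{Q\setminus D_0}\big[(1+\lambda H)^q+(\lambda H)^q\big]dx-\ell^2\longrightarrow J\quad\text{as }\ell\to\infty.$$
By Lemma \ref{lemJ}, we can fix $\ell$, then $d\ge10$, and then $c_1\in(0,1)$ such that
\begin{equation}\label{eqcell}
\int_{Q\setminus D_0}\big[(1+\lambda H)^q+(\lambda H)^q\big]dx+\ell^2\Big(\frac{C_\ell}d\Big)^q\le(1-c_1)\,\ell^2.
\end{equation}

\subsection{The stacks}
A \emph{plate} is a closed horizontal disc from which finitely many open discs, with disjoint closures contained in its interior, have been removed. A \emph{stack} is a finite union $K$ of disjoint plates, with $D_0\subset K\subset B(0,2)$. The function $u_K$ is continuous, and it is smooth up to each face of a plate away from the edges. Let $k_+$ and $k_-$ be its normal derivatives on the upper and lower faces. The edges are polar, so $e_K=(k_++k_-)\,\sigma|_K$. Define
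$$\Phi(K)=\int_K(k_+^q+k_-^q)\,d\sigma.$$
For $K=D_0$ we have $k_\pm=c(1-|x|^2)^{-1/2}$, and hence $\Phi(D_0)<\infty$.

\begin{lemma}\label{lemstack}
There are stacks $K$ for which $\Phi(K)$ is arbitrarily small.
\end{lemma}

\begin{proof}
Given a stack $K$ with $\Phi(K)<\infty$, we will find a stack $K'$ with $\Phi(K')\le(1-c_1/8)\Phi(K)$. After a reflection we may assume that $\int k_+^q\,d\sigma\ge\Phi(K)/2$. By Vitali's theorem, there are finitely many disjoint closed discs $D$ in the relative interior of $K$ with $\sum_D\int_Dk_+^q\,d\sigma\ge\Phi(K)/4$.

For a small $\delta>0$, call the squares $\delta(Q+\ell j)$, $j\in\mathbb Z^2$, \emph{cells}. From each $D$ remove a disc of radius $\delta$ at the center of every cell contained in $D$, and translate the result upwards by $\delta d$. This gives a plate $S_D$. Let $K'=K\cup\bigcup_DS_D$, and write $u'$ and $k'_\pm$ for the associated functions. Then $u'\le u_K$, and so $k'_\pm\le k_\pm$ on $K$. It suffices to prove that, for each $D$,
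\begin{equation}\label{eqD}
\limsup_{\delta\to0}\Big(\int_D(k_+')^q\,d\sigma+\int_{S_D}\big[(k'_+)^q+(k'_-)^q\big]d\sigma\Big)\le(1-c_1)\int_Dk_+^q\,d\sigma.
\end{equation}
The constants below may depend on $K$ and $D$, but not on $\delta$.

Within distance $4\delta$ of $S_D$ we have $u'\le u_K\lesssim\delta$. Let $X\in S_D$ be at distance $\rho$ from the edges of $S_D$. Then $X$ lies in a disc $D'\subset S_D$ of radius $\delta$, at distance at least $\min(\rho,\delta)$ from its rim. By the maximum principle, $u'\lesssim\delta\,u_{D'}$ in the ball of radius $2\delta$ concentric with $D'$. Consequently,
\begin{equation}\label{eqedge}
k'_\pm(X)\lesssim(1+\delta/\rho)^{1/2}.
\end{equation}
As $q<2$, each cell contributes $O(\delta^2)$ to the left hand side of \eqref{eqD}. The cells meeting the rim of $D$ contribute $O(\delta)$ altogether.

Fix $X_0$ in the interior of $D$ and put $k_0=k_+(X_0)$. Let $X_\delta$ be the point at height $\delta d$ above the center of a cell containing $X_0$. Define $V_\delta(X)=\delta^{-1}u'(X_\delta+\delta X)$ for $t>-d$, and $V_\delta=0$ for $t\le-d$. Locally uniformly,
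$$0\le V_\delta\le(k_0+o(1))(t+d)_+.$$
Together with the barriers above, this makes the functions $V_\delta$ locally equicontinuous. Let $V$ be any limit as $\delta\to0$. It is non-negative, continuous, and harmonic in $\{t>-d\}\setminus\Sigma$, and it vanishes elsewhere. Hence it is subharmonic.

The function $V-k_0W$ is subharmonic outside $\Sigma$, bounded above, and zero on $\Sigma$. Brownian motion hits $\Sigma$ almost surely, so $V\le k_0W$. The normal derivatives of $V$ on $\Sigma$ are therefore at most $k_0(1+\lambda H)$ and $k_0\lambda H$. In the slab $\{-d<t<0\}$ the maximum principle gives $V\le k_0C_\ell(t+d)/d$. So the normal derivative on $\{t=-d\}$ is at most $k_0C_\ell/d$.

By Schwarz reflection, the normal derivatives of $V_\delta$ converge away from the edges. From \eqref{eqedge}, dominated convergence, and \eqref{eqcell}, the contribution of the cell containing $X_0$ is at most $\big((1-c_1)k_0^q+o(1)\big)(\delta\ell)^2$. Now \eqref{eqD} follows from the reverse Fatou lemma in the variable $X_0$.
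\end{proof}

\section{Proof of Theorem \ref{teo2}}

\subsection{Replacing a stack by small copies of a set}
Let $K$ be a stack with $\Phi(K)<\infty$. For $\delta>0$, take a maximal $10\delta$-separated set $\{X_i\}\subset K$ and put $T_iX=X_i+\delta X$. If $\delta$ is small, the balls $T_iB(0,4)$ are disjoint and contained in $B(0,2)$. Set $c_0=\frac12\capp D_0$.

\begin{lemma}\label{lemrep}
There is an absolute constant $C_1$ such that the following holds when $\delta$ is small enough, depending only on $K$. Let $F\subset\overline B(0,2)$ be compact with $\capp F\ge c_0$, and let $F'=\bigcup_iT_iF$. Then $\capp F'\ge c_0$ and
$$\sum_ie_{F'}(T_iF)^q\le C_1\,\delta^{2(q-1)}\,\Phi(K).$$
\end{lemma}

\begin{proof}
The balls $B_i=\overline B(X_i,10\delta)$ cover $K$ with bounded overlap. We take $\delta$ so small that each ball $3B_i$ meets only one plate and $\sigma(K\cap B(X_i,\delta))\ge\delta^2$. All constants in this proof are absolute.

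Let $z=(u_{F'}-u_K)_+$. This function has finite Dirichlet integral, tends to $0$ at infinity, and vanishes q.e.\ on $F'$. Also $0\le z\le1$. Test the equation $\Delta(u_{F'}-u_K)=e_{F'}-e_K$ with $(z+\varepsilon)^{q-1}-\varepsilon^{q-1}$ and let $\varepsilon\to0$. We obtain
\begin{equation}\label{eqen}
\mathcal D:=\int|\nabla z^{q/2}|^2\,dX\lesssim\int z^{q-1}\,de_K\lesssim\Big(\int_Kz^q\,d\sigma\Big)^{1-1/q}\Phi(K)^{1/q}.
\end{equation}
In $B_i$, the function $z^{q/2}$ vanishes q.e.\ on the set $T_iF$, which has capacity at least $c_0\delta$. Maz'ya's capacitary Poincar\'e inequality \cite{M} and the trace inequality give
$$\frac1{\delta^2}\int_{B_i}z^q\,dX+\frac1\delta\int_{K\cap B_i}z^q\,d\sigma\lesssim\int_{B_i}|\nabla z^{q/2}|^2\,dX.$$
Sum over $i$ and use \eqref{eqen}. It follows that
\begin{equation}\label{eqz}
\mathcal D+\int z^{q-1}\,de_K\lesssim\delta^{q-1}\Phi(K),\qquad\sum_i\int_{B_i}z^q\,dX\lesssim\delta^{q+1}\Phi(K).
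\end{equation}
On $K$ we have $u_{F'}=z\le z^{q-1}$. Hence, for small $\delta$,
$$\capp F'\ge\int Ue_K\,de_{F'}=\int(1-u_{F'})\,de_K\ge\capp K-C\delta^{q-1}\Phi(K)\ge c_0.$$

Next, by \eqref{eqmean},
$$e_{F'}(T_iF)\lesssim\delta\,m_{B_i}z+\delta\,m_{B_i}u_K.$$
By \eqref{eqz} and Jensen's inequality, $\sum_i(\delta\,m_{B_i}z)^q\lesssim\delta^{2q-2}\Phi(K)$. To treat the other term, let $k^*$ be the planar Hardy--Littlewood maximal function of $k_++k_-$, taken on each plate separately. For $Y\in K\cap B(X_i,\delta)$, the second estimate in \eqref{eqmean} gives
$$m_{B_i}u_K\lesssim m_{B(Y,11\delta)}u_K\lesssim\delta\,k^*(Y).$$
We average the $q$-th power over $Y$ and use the maximal theorem:
\[\sum_i(\delta\,m_{B_i}u_K)^q\lesssim\delta^{2q-2}\int_K(k^*)^q\,d\sigma\lesssim\delta^{2q-2}\,\Phi(K).\qedhere\]
\end{proof}

\subsection{The Cantor set}
With $K$ and $\delta$ as in Lemma \ref{lemrep}, let $F_0=\overline B(0,2)$ and $F_{j+1}=\bigcup_iT_iF_j$. These sets decrease to the self-similar set $E=\bigcup_iT_iE$. By induction $\capp F_j\ge c_0$, and so $\capp E\ge c_0$. By self-similarity and Wiener's criterion, all points of $E$ are regular. Let $\nu=e_E/\capp E$. Lemma \ref{lemrep} with $F=E$ gives
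\begin{equation}\label{eqfirst}
\sum_i\nu(T_iE)^q\le C_1c_0^{-q}\,\delta^{2(q-1)}\,\Phi(K).
\end{equation}

For a word $I=(i_1,\dots,i_j)$, write $T_I=T_{i_1}\circ\dots\circ T_{i_j}$. We claim that
\begin{equation}\label{eqqb}
\nu(T_IT_iE)\le C_2\,\nu(T_IE)\,\nu(T_iE),
\end{equation}
where $C_2$ is absolute. The balls $T_IB(0,4)$ with $|I|=j$ are disjoint. So $v=u_E\circ T_I$ is positive and harmonic in $B(0,4)\setminus E$, and it vanishes on $E$. On $\partial B(0,3)$ we have $u_E\ge1/3$, and by Harnack's inequality $v\approx m$ there for some $m>0$. The maximum principle gives $C^{-1}mu_E\le v\le Cmu_E$ in $B(0,3)$. A continuous non-negative function which vanishes on $E$ and is harmonic elsewhere is subharmonic. Applying this to the two differences, we find that $\Delta v\approx m\,e_E$ on $E$. Thus $\nu(T_IA)\approx\nu(T_IE)\,\nu(A)$ for all Borel sets $A\subset E$, which proves \eqref{eqqb}.

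By Lemma \ref{lemstack}, we can choose $K$ so that $C_2^qC_1c_0^{-q}\Phi(K)\le1/2$. Then \eqref{eqfirst} and \eqref{eqqb} imply
$$\sum_{|I|=j}\nu(T_IE)^q\le2^{-j}\,\delta^{2(q-1)j}.$$
A ball of radius $\delta^j$ centered in $E$ meets only one of the sets $T_IE$ with $|I|=j$. So, with $\varepsilon=\log2/\log(1/\delta)$, and with constants now depending on $E$,
\begin{equation}\label{eqnu}
\int\Big(\frac{\nu(B(X,r))}{r^2}\Big)^{q-1}d\nu(X)\lesssim r^\varepsilon\quad\text{for }0<r\le1.
\end{equation}

\subsection{The estimate for harmonic measure}
Let $\Omega=(\R^3\setminus E)\times\R^{n-2}$. By Harnack's inequality, $\dim_q\omega$ does not depend on the pole. We take the pole $(P,0)$, with $P\in\R^3$ and $|P|=5$. In $\{|X|\le3\}\times\R^{n-2}$, the Green function is bounded and tends to $0$ at infinity. By the maximum principle, $g(X,y)\lesssim u_E(X)$ there.

When $n=2$, the argument used for \eqref{eqqb} then gives $\omega\lesssim\nu$. For general $n$, the projection of $\omega$ to $\R^3$ is the harmonic measure of $\R^3\setminus E$ with pole $P$, so it is also bounded by $C\nu$. By \eqref{eqmean}, for $X\in E$ and $r\le1/2$,
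$$\Theta_\omega\big((X,y),r\big)\lesssim\frac1r\,m_{B(X,2r)}u_E\lesssim\sum_{j\ge0}2^{-j}\,\frac{\nu(B(X,2^{1-j}r))}{(2^{1-j}r)^2}.$$
The function $s\mapsto s^{q-1}$ is subadditive, and so \eqref{eqnu} yields
$$\int\Theta_\omega(\cdot,r)^{q-1}\,d\omega\lesssim r^\varepsilon.$$
Therefore $\dim_{9/8}\omega\ge n+8\varepsilon>n$. \qed

\begin{thebibliography}{AHM}
\bibitem[AM]{AM} V. Agostiniani and L. Mazzieri, \emph{Monotonicity formulas in potential theory}, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem[AHM]{AHM} J. Azzam, S. Hofmann, J. M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa and A. Volberg, \emph{Rectifiability of harmonic measure}, Geom. Funct. Anal. 26 (2016).
\bibitem[BJ]{BJ} M. Badger and R. Jain, \emph{Universal dimension drop for harmonic measure}, arXiv:2612.15393.
\bibitem[Bo]{Bo} J. Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987).
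\bibitem[C]{C} L. Carleson, \emph{On the support of harmonic measure for sets of Cantor type}, Ann. Acad. Sci. Fenn. 10 (1985).
\bibitem[CS]{CS} M. J. Colbrook and S. Sadeghi, \emph{A dimension-independent gap for harmonic measure}, arXiv:2612.11001.
\bibitem[G]{G} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963).
\bibitem[J]{J} J. D. Jackson, \emph{Classical Electrodynamics}, 3rd ed., Wiley, 1999.
\bibitem[JW]{JW} P. W. Jones and T. Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. 161 (1988).
\bibitem[LVV]{LVV} J. L. Lewis, G. C. Verchota and A. L. Vogel, \emph{Wolff snowflakes}, Pacific J. Math. 218 (2005).
\bibitem[LV]{LV} J. L. Lewis and A. L. Vogel, \emph{Symmetry theorems and uniform rectifiability}, Bound. Value Probl. (2007).
\bibitem[M]{M} V. Maz'ya, \emph{Sobolev Spaces}, Springer, 1985, Chapter 10.
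\bibitem[SW]{SW} E. M. Stein and G. Weiss, \emph{On the theory of harmonic functions of several variables I}, Acta Math. 103 (1960).
\bibitem[T]{T} X. Tolsa, \emph{The mutual singularity of harmonic measure and Hausdorff measure of codimension smaller than one}, arXiv:1901.07783.
\bibitem[W]{W} T. Wolff, \emph{Counterexamples with harmonic gradients in $\R^3$}, in Essays on Fourier Analysis in Honor of Elias M. Stein, Princeton Univ. Press, 1995.
\end{thebibliography}

\end{document}
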